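\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\rn}{\mathbb R^N}
\newcommand{\Hm}{{\mathcal H}^{N-1}}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}

\title[The Robin Faber-Krahn inequality with optimal constant]{The quantitative Faber-Krahn inequality for the Robin Laplacian with a constant of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an absolute factor, the best constant in the quantitative Faber-Krahn inequality for the Robin Laplacian in $\rn$. The relative deficit of the first eigenvalue is at least $c/N$ times the square of the Fraenkel asymmetry, with $c$ independent of the dimension, of the Robin parameter and of the measure of the set. Dirichlet conditions are included. As part of the proof, we obtain the quantitative isoperimetric inequality with the optimal dependence on the dimension.
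\end{abstract}

\maketitle

\section{Introduction and Main result}

Let $N\ge2$ and $\beta>0$. For a bounded Lipschitz open set $\Omega\subset\rn$ with outer normal $\nu$, let $\lambda_{1,\beta}(\Omega)$ be the lowest eigenvalue of
\[
\begin{cases}
-\Delta u=\lambda u&\text{in }\Omega,\\
\partial_\nu u+\beta u=0&\text{on }\partial\Omega .
\end{cases}
\]
The definition for general open sets of finite measure is recalled in Section 2. We write $\lambda_{1,\infty}$ for the first Dirichlet eigenvalue. If $B$ is a ball with $|B|=|\Omega|$, then $\lambda_{1,\beta}(\Omega)\ge\lambda_{1,\beta}(B)$, by the work of Bossel \cite{Bo}, Daners \cite{Da}, and Bucur and Giacomini \cite{BG}. In terms of the {\sl Fraenkel asymmetry}
\[
\A(\Omega)=\min_{z\in\rn}\frac{|\Omega\Delta(z+B)|}{|B|},
\]
Bucur, Ferone, Nitsch and Trombetti \cite{BFNT} proved the refinement
\begin{equation}\label{old}
\lambda_{1,\beta}(\Omega)-\lambda_{1,\beta}(B)\ge c(N,\beta,|\Omega|)\,\A^2(\Omega).
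\end{equation}
The exponent is sharp, but their constant tends to zero as $\beta\to+\infty$. They point out that for this reason \eqref{old} does not recover the Dirichlet inequality of Brasco, De Philippis and Velichkov \cite{BDV}.

Our main result gives the correct size of the constant in all three parameters.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, for every $N\ge2$, every $\beta\in(0,+\infty]$ and every nonempty open set $\Omega\subset\rn$ of finite measure,
\begin{equation}\label{new}
\lambda_{1,\beta}(\Omega)-\lambda_{1,\beta}(B)\ge \frac cN\,\lambda_{1,\beta}(B)\,\A^2(\Omega).
\end{equation}
For each choice of $N$, $\beta$ and $|\Omega|$, the inequality is false with $c>2$.
\end{theorem}

Equivalently, if $R$ is the radius of $B$, the best constant in \eqref{old} lies between two absolute multiples of $\min\{\beta/R,\ N/R^2\}$; see \eqref{size}.

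In the limit $\beta\to0$, \eqref{new} becomes a statement about perimeters, and we have to prove that statement first. For a set $E$ of finite perimeter and finite positive measure, let $D(E)=P(E)/P(B)-1$, where $B$ is a ball with $|B|=|E|$. Let $K_N$ be the least constant such that
\begin{equation}\label{KN}
\A^2(E)\le K_N\,D(E)
\end{equation}
for all such $E\subset\rn$. Fusco, Maggi and Pratelli \cite{FMP} proved that $K_N$ is finite. The transportation proof of Figalli, Maggi and Pratelli \cite{FiMP} gives an explicit bound, which grows like a high power of $N$.

\begin{theorem}\label{iso}
There is an absolute constant $C$ such that $N\le K_N\le CN$ for every $N\ge2$.
\end{theorem}

Let us compare these results with the work that followed \cite{BFNT}. Another proof of \eqref{old} in the plane is given in \cite{ABCMP}. Nitsch, Trombetti and Villone \cite{NTV} use \eqref{old} to show that the deficit also controls the fourth power of the $L^2$ distance between the eigenfunctions, again with a constant depending on $N,\beta,|\Omega|$. That distance is not considered here. For $\beta=+\infty$, the constant in \cite{BDV} comes from a compactness argument, and a computable dimensional constant was found recently by Guerra, Machado and Ramos \cite{GMR}. Their proof goes through the Kohler-Jobin inequality, which has no known Robin counterpart. To our knowledge, the uniformity in $\beta$ in Theorem \ref{main} is new in every dimension, and the order in $N$ is new also for Dirichlet conditions and for the perimeter.

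Stability with the optimal dimensional dependence was obtained for the Sobolev inequality by Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} when $p=2$, and by Zhou and Zou \cite{ZZ} for each fixed $p>1$. Theorem \ref{iso} concerns the geometric endpoint $p=1$.

\medskip
\noindent{\bf Strategy of the proof:}
\begin{itemize}
\item {\bf Step 1.} We prove Theorem \ref{iso}. Close to the ball, we estimate the excess of Fusco and Julin \cite{FJ} along rays. Moderate displacements of the boundary are controlled by the spectral gap of the sphere, as in Fuglede \cite{Fu}. Large ones are controlled by applying the isoperimetric inequality to the outer part of the set, after collapsing a ball to a point. A continuous path of polarizations then removes the closeness assumption. The splitting according to size and the passage from local to global are modelled on \cite{DEFFL}. Paths of polarizations, and dual vector fields built from the inverse Laplacian of the sphere, are also used in \cite{ZZ}.

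\item {\bf Step 2.} For a function $u$ of almost minimal Robin energy, we show that the proportion of $\{u>t\}$ lying in the ball with the same volume and a fixed center can hardly decrease as $t$ decreases. The idea of transporting the asymmetry along the level sets, by controlling the oscillation of $|\nabla u|$, is due to \cite{GMR}. Nonlocal versions, including a one-sided one, are in \cite{GNR,WL}. Our estimate allows for the part of the level sets which lies on $\partial\Omega$ and, unlike that of \cite{GMR}, needs no strong form of the isoperimetric inequality.

\item {\bf Step 3.} We apply \eqref{KN} to a single level set and use Step 2 to reach $\Omega$. The level is chosen according to the profile of $u$, and this choice makes the result uniform in $N$ and $\beta$.
\end{itemize}

\section{The Robin eigenvalue problem}

We denote by $B_r(z)$ the ball of center $z$ and radius $r$, and put $B_r=B_r(0)$, $\omega=|B_1|$ and $P_r=P(B_r)=N\omega r^{N-1}$. The letter $C$ stands for absolute constants. In this section $0<\beta<+\infty$ and $\lambda=\lambda_{1,\beta}(B_1)$.

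\medskip
\noindent{\bf The Robin eigenvalue on balls.}
Let $j=j_1<j_2<\dots$ be the positive zeros of $J_{N/2-1}$. Then $\lambda<j^2=\lambda_{1,\infty}(B_1)$ and
\[
N^2/4\le j^2\le N(N+4)/2 .
\]
The first bound follows from $N\int v^2=-2\int v\,x\cdot\nabla v$ for $v\in H^1_0(B_1)$, and the second by testing with $1-|x|^2$.

The first Robin eigenfunction of $B_1$ has the profile $w(r)=r^{1-N/2}J_{N/2-1}(\sqrt\lambda r)$. Put $\ell_i=j_i/\sqrt\lambda$ and $\ell=\ell_1>1$. By the product formula for Bessel functions \cite[\S15.41]{Wa}, $w$ is a multiple of $\prod_i(1-r^2/\ell_i^2)$. Hence
\begin{equation}\label{series}
b(r):=-\frac{w'(r)}{w(r)}=\sum_i\frac{2r}{\ell_i^2-r^2},\qquad
b'(r)=\sum_i\Big(\frac1{(\ell_i-r)^2}+\frac1{(\ell_i+r)^2}\Big).
\end{equation}
The eigenvalue equation reads
\begin{equation}\label{ric}
(bP_r)'=(\lambda+b^2)P_r,\qquad b(1)=\beta,
\end{equation}
and it gives $b'(0)=\lambda/N$.

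\begin{lemma}\label{ball}
The function $b$ is increasing and convex on $[0,1]$. Moreover, for $0<r<1$:
\begin{itemize}
\item[(i)] if $r\le\ell/\sqrt2$ then $rb'(r)\le3b(r)$, and if $r\ge\ell/\sqrt2$ then $b(r)\ge N/8$;
\item[(ii)] if $a=1+(1-r)/4$, then $a\,b(ar)\le b(r)+(1-r)b'(r)\le\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{series}, $b$ has nonnegative Taylor coefficients and $b(0)=0$. So $b$ is increasing and convex, and $\lambda r/N\le b(r)\le rb'(r)$. Termwise differentiation gives $rb'/b\le(\ell^2+r^2)/(\ell^2-r^2)$, which proves the first part of (i). If $r\ge\ell/\sqrt2$, then $b(r)\ge\lambda r^2/N\ge j^2/(2N)\ge N/8$.

In (ii) we have $ar<1$ and $\ell_i-ar\ge\frac34(\ell_i-r)$, so $b'(ar)\le2b'(r)$. For $1\le s\le a$ it follows that
\[
\frac d{ds}\big(s\,b(sr)\big)=b(sr)+sr\,b'(sr)\le2b'(ar)\le4b'(r).
\]
Integrating gives the first inequality. The second is convexity.
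\end{proof}

Formula \eqref{series} also gives $\lambda/N\le\beta\le(\lambda/N)(1-\lambda/j^2)^{-1}$. Therefore
\begin{equation}\label{size}
\Big(\frac1{N\beta}+\frac1{j^2}\Big)^{-1}\le\lambda\le\min\{N\beta,\,j^2\}.
\end{equation}
In particular $\lambda$ is comparable with $\min\{N\beta,N^2\}$, and $\lambda\to j^2$ as $\beta\to+\infty$.

\medskip
\noindent{\bf The Robin eigenvalue in nonsmooth open sets.}
We use the framework of \cite{BG,BFNT}. The class $SBV^{1/2}(\rn)$ consists of the functions $u\ge0$ with $u^2\in SBV(\rn)$. For these one sets $J_u=J_{u^2}$, $u^\pm=\sqrt{(u^2)^\pm}$, $\nabla u=1_{\{u>0\}}\nabla(u^2)/(2u)$, and
\[
\E(u)=\int_{\rn}|\nabla u|^2dx+\beta\int_{J_u}\big((u^+)^2+(u^-)^2\big)\,d\Hm .
\]
Then $\lambda_{1,\beta}(\Omega)$ is the infimum of $\E(u)/\int u^2$ over the nonzero $u\in SBV^{1/2}(\rn)$ which vanish a.e.\ outside $\Omega$ and satisfy $\Hm(J_u\setminus\partial\Omega)=0$. On bounded Lipschitz sets this is the usual eigenvalue. We have
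\begin{equation}\label{scale}
\lambda_{1,\beta}(s\Omega)=s^{-2}\lambda_{1,s\beta}(\Omega),\qquad
\lambda_{1,\beta}(\Omega)\le\lambda_{1,\infty}(\Omega).
\end{equation}

We call $u\in SBV^{1/2}(\rn)$ {\sl admissible} if
\[
\E(u)<+\infty,\qquad \int u^2=1,\qquad |\{u>0\}|\le\omega,\qquad \nabla u\ne0\ \text{ a.e.\ in }\{u>0\}.
\]
The last condition can be arranged by a small perturbation. Indeed, let $u_\varepsilon=u\,e^{\varepsilon\arctan x_1}$. The sets $\{u>0,\ \nabla u_\varepsilon=0\}$ are disjoint for distinct $\varepsilon$, so all but countably many of them are negligible. Moreover, the Rayleigh quotient of $u_\varepsilon$ tends to that of $u$ as $\varepsilon\to0$.

\medskip
\noindent{\bf Analysis of the level sets.}
Let $u$ be admissible. For $t\ge 0$ put
\[
U_t=\{u>t\},\qquad \mu(t)=|U_t|=\omega\,r(t)^N .
\]
For a.e.\ $t>0$ the set $U_t$ has finite perimeter, and we split its reduced boundary into $\Sigma_t=\partial^*U_t\setminus J_u$ and $\Gamma_t=\partial^*U_t\cap J_u$. The precise representative of $u$ equals $t$ at $\Hm$-a.e.\ point of $\Sigma_t$. The coarea formula \cite[Theorem 3.40]{AFP}, applied to $u^2$, gives for Borel $f\ge0$
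\begin{equation}\label{coarea}
\int f|\nabla u|\,dx=\int_0^\infty\!\!\int_{\Sigma_t}f\,d\Hm dt,\qquad
\int_{J_u}\!\big((u^+)^2-(u^-)^2\big)d\Hm=\int_0^\infty\! 2t\,\Hm(\Gamma_t)\,dt .
\end{equation}
Taking $f=1_{U_t}/|\nabla u|$, we see that $\mu$ is absolutely continuous. So is $r$, locally where it is positive. With the notation $\dot r=-r'\ge0$,
\begin{equation}\label{speed}
P_{r(t)}\,\dot r(t)=\int_{\Sigma_t}\frac{d\Hm}{|\nabla u|}\qquad\text{for a.e. $t$ with $r(t)>0$}.
\end{equation}
Since $\mu$ is continuous, we also have, for Borel $f\ge0$,
\begin{equation}\label{equi}
\int_{U_t}f(r(u))\,dx=\int_0^{r(t)}f(s)P_s\,ds .
\end{equation}

The next statement is the inequality behind the method of Bossel and Daners, written for an arbitrary function and with the remainder terms kept.

\begin{proposition}\label{bossel}
Let $u$ be admissible and let $\varphi:(0,\infty)\to[0,\beta]$ be a Borel function. Then
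\begin{equation}\label{bos}
\E(u)\ge\int_0^\infty G_\varphi(t)\,dt+\int_0^\infty2t\Big[\varphi(t)P_{r(t)}-\int_{U_t}\varphi(u)^2dx\Big]dt,
\end{equation}
where
\[
G_\varphi(t)=\int_{\Sigma_t}\frac{(|\nabla u|-t\varphi(t))^2}{|\nabla u|}\,d\Hm
+2t\varphi(t)\big(P(U_t)-P_{r(t)}\big)+2t(\beta-\varphi(t))\Hm(\Gamma_t)\ge0 .
\]
\end{proposition}

\begin{proof}
Write $|\nabla u|^2=(|\nabla u|-u\varphi(u))^2+2u\varphi(u)|\nabla u|-u^2\varphi(u)^2$. Apply \eqref{coarea} to the first two terms and to the jump energy, and Fubini's theorem to the third term. Then use $P(U_t)=\Hm(\Sigma_t)+\Hm(\Gamma_t)$.
\end{proof}

From now on, $G$ denotes $G_\varphi$ for $\varphi(t)=b(r(t))$. For this choice the bracket in \eqref{bos} equals $\lambda\mu(t)$, by \eqref{ric} and \eqref{equi}. Hence
\begin{equation}\label{G}
\int_0^\infty G(t)\,dt\le\E(u)-\lambda .
\end{equation}
A discontinuous choice of $\varphi$ gives a pointwise lower bound for the levels.

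\begin{lemma}\label{lower}
Let $u$ be admissible, $\delta>0$ and $\E(u)\le(1+\delta)\lambda$. If $t>0$ satisfies $\int_{U_t}u^2\ge\frac12$ and $r=r(t)\le1-8\delta$, then
\[
t^2P_r\,b'(r)\ge\lambda/8 .
\]
In particular, $r(0)\ge1-8\delta$.
\end{lemma}

\begin{proof}
Let $a=1+(1-r)/4$. Take $\varphi(s)=a\,b(ar(s))$ for $s>t$, and $\varphi(s)=b(r(s))$ for $s\le t$. By Lemma \ref{ball}(ii), $0\le\varphi\le\beta$. The function $a\,b(a\,\cdot)$ solves the differential equation in \eqref{ric} with $a^2\lambda$ in place of $\lambda$. So the bracket in \eqref{bos} at the level $s$ equals $a^2\lambda\mu(s)$ if $s>t$, and it equals
\[
\lambda\mu(s)+(a^2-1)\lambda\mu(t)-\big(a\,b(ar)-b(r)\big)P_r
\]
if $s\le t$. Integrating against $2s\,ds$ and using Lemma \ref{ball}(ii) again, we get
\[
\delta\lambda\ge(a^2-1)\lambda\int_{U_t}u^2dx-\big(a\,b(ar)-b(r)\big)t^2P_r
\ge(1-r)\Big(\frac\lambda4-t^2P_r\,b'(r)\Big).
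\]
Since $\delta\le(1-r)/8$, the inequality follows. If $r(0)<1-8\delta$, it applies to all small $t>0$, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{main}}

\noindent{\bf Step 1.} We prove Theorem \ref{iso}, starting with a local version in high dimension.

\begin{proposition}\label{local}
There are absolute constants $\eta,C>0$ such that, if $N\ge700$ and $E\subset\rn$ is a set of finite perimeter with $\A(E)<2\eta$, then $\A^2(E)\le CN\,D(E)$.
\end{proposition}

\begin{proof}
By scaling and polyhedral approximation \cite[Chapter 13]{Ma}, we may assume that $|E|=\omega$ and that $E$ is the interior of a finite union of simplices. Let $\sigma$ be the uniform probability measure on the unit sphere, and write $\bar f=\int f\,d\sigma$. We put
\[
n=N-1,\qquad p=\frac{2N}n=2+\frac2n,\qquad\theta=\frac x{|x|},\qquad y=|x|^{n/2},\qquad I=\Big(\frac14,\frac54\Big).
\]
In these coordinates
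\begin{equation}\label{vol}
dx=\omega\,p\,y^{p-1}dy\,d\sigma=P_1\,\frac2n\,|x|\,y\,dy\,d\sigma .
\end{equation}
Let $E_\theta=\{y>0:y^{2/n}\theta\in E\}$, and
\[
\xi_\theta=1_{E_\theta}-1_{(0,1)},\qquad g(\theta)=\int_I\xi_\theta\,dy=|E_\theta\cap I|-\frac34\in\Big[-\frac34,\frac14\Big].
\]

\smallskip
\noindent{\sl Choice of the center.}
Let $\Psi(x)=1-1/\hat y$, where $\hat y=\max\{\frac14,\min\{y,\frac54\}\}$. This Lipschitz function takes values in $[-3,\frac15]$ and has the sign of $|x|-1$. Hence
\[
\int_E\Psi(x-z)\,dx-\int_{B_1}\Psi\,dx=\int_{E\Delta B_1(z)}|\Psi(x-z)|\,dx .
\]
The left side is a differentiable function of $z$, and it equals its supremum for large $|z|$. So it has a minimum, which is at most $3\omega\A(E)$. Translate $E$ so that the minimum is attained at $z=0$. Since $\nabla\Psi\,dx=P_1\,\theta\,1_I(y)\,dy\,d\sigma$, stationarity gives
\begin{equation}\label{orth}
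\int g(\theta)\,\theta\,d\sigma=0 .
\end{equation}
For $0<\tau<\frac15$ we have $|\{|\Psi|\le\tau\}|\le C\tau\omega$ by \eqref{vol}. Therefore $\alpha:=|E\Delta B_1|/\omega\le C\tau+3\A(E)/\tau$. Taking $\tau=\sqrt{\A(E)}$ gives $\alpha\le C\sqrt\eta$. We may thus assume that $\alpha$ is smaller than any prescribed absolute constant. In particular, we assume $\alpha\le e^{-L}$, where $L=1000$.

\smallskip
\noindent{\sl The deficit along rays.}
For a.e.\ $\theta$, the set $E_\theta$ is a finite union of intervals whose endpoints differ from $\frac14$ and $\frac54$. Let $\nu_r=\nu\cdot\theta$ on $\partial E$, and let $\nu_r^-$ be its negative part. By the area formula,
\begin{equation}\label{area}
\frac1{P_1}\int_{\partial E}f\,\nu_r\,d\Hm=\int\sum_{y\in\partial E_\theta,\ y>0}\pm\,y^2f(y^{2/n}\theta)\,d\sigma ,
\end{equation}
with the sign $+$ at right endpoints, where $\nu_r>0$, and the sign $-$ at left endpoints, where $\nu_r<0$. Let $\cN_0(\theta)$ be the sum of $y^2$ over the left endpoints $y<\frac14$. Let $\cN_1(\theta)$ be the number of left endpoints $y>\frac14$.

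Let $e_0,e_1,e_2$ be the integrals of $n(1-\nu_r)/P_1$ over the parts of $\partial E$ where $y<\frac14$, $y\in I$ and $y>\frac54$, respectively. Formula \eqref{area} with $f=1$ gives $nD(E)=e_0+e_1+e_2+n\iint2y\,\xi_\theta\,dy\,d\sigma$. The volume constraint is $\iint y^{p-1}\xi_\theta\,dy\,d\sigma=0$. Hence
\begin{equation}\label{def}
nD(E)=e_0+e_1+e_2-2\iint|k(y)|\,|\xi_\theta|\,dy\,d\sigma,\qquad k(y)=n(y^{p-1}-y),
\end{equation}
because both $k$ and $\xi_\theta$ have the sign of $y-1$.

For $y<1$ we have $|k|\le ny$ and $|k|\le2y\log(1/y)\le2(1-y)$. The derivative $k'=(n+2)y^{2/n}-n$ is increasing, and for $y\ge1$ it satisfies $k'\le2y^{2/n}(1+\log y)\le2y^{p-1}$. In particular,
\begin{equation}\label{k}
|k(y)|\le\frac52|y-1|\quad\text{on }\Big(0,\frac54\Big),\qquad 2\int_0^1|k|\,dy=\frac nN\le1 .
\end{equation}

\smallskip
\noindent{\sl The inner region.}
Since $1-\nu_r\ge2\nu_r^-$, \eqref{area} gives
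\begin{equation}\label{e0}
e_0\ge2n\,\overline{\cN_0}.
\end{equation}

\smallskip
\noindent{\sl The middle region.}
Let $\Delta_S$ and $\nabla_S$ be the Laplacian and the gradient on the sphere. The function $\psi=\int_0^\infty e^{s\Delta_S}(g-\bar g)\,ds$ solves $-\Delta_S\psi=g-\bar g$. As $g$ is bounded, $\psi\in C^1\cap W^{2,2}$. The eigenvalue of $-\Delta_S$ on harmonics of degree two is $2N$, so \eqref{orth} implies
\begin{equation}\label{gap}
\int|\nabla_S\psi|^2d\sigma\le\frac1{2N}\int(g-\bar g)^2d\sigma .
\end{equation}
The sphere has Ricci curvature $\varrho=N-2$, and therefore \cite[Theorem 4.7.2]{BGL}
\[
|\nabla_Se^{s\Delta_S}f|^2\le\frac{\varrho}{e^{2\varrho s}-1}\,\|f\|_\infty^2 .
\]
Taking $f=g+\frac14$ and integrating in $s$, we get $|\nabla_S\psi|\le\pi/(4\sqrt{N-2})$. On the shell $\{y\in I\}$, the field $Z=-4\nabla_S\psi(\theta)/y$ is orthogonal to $\theta$ and satisfies $|Z|\le4\pi/\sqrt{N-2}\le\frac12$. Consequently
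\begin{equation}\label{young}
1-\nu_r\ge Z\cdot\nu-\frac9{16}|Z|^2\nu_r+\nu_r^- .
\end{equation}
Indeed, for $\nu_r\ge0$ this follows from the Cauchy-Schwarz inequality and $(1-\frac9{16}|Z|^2)^2+|Z|^2\le1$. For $\nu_r<0$ it follows from $|Z|+\frac9{16}|Z|^2\le1$.

We integrate \eqref{young} over $\partial E\cap\{y\in I\}$. The field $Z$ has no flux through the two spheres, and $\operatorname{div}Z=4(g-\bar g)/(|x|y)$. By the divergence theorem and \eqref{vol},
\[
\frac1{P_1}\int_{\partial E\cap\{y\in I\}}Z\cdot\nu\,d\Hm=\frac8n\int(g-\bar g)\,|E_\theta\cap I|\,d\sigma=\frac8n\int(g-\bar g)^2d\sigma .
\]
The signs in \eqref{area} alternate along each ray, so
\[
\frac1{P_1}\int_{\partial E\cap\{y\in I\}}|Z|^2\nu_r\,d\Hm\le16\int|\nabla_S\psi|^2d\sigma .
\]
Together with \eqref{gap}, this gives
\begin{equation}\label{e1}
e_1\ge\frac72\int(g-\bar g)^2d\sigma+\frac n{16}\int\#\{\text{left endpoints of $E_\theta$ in }I\}\,d\sigma .
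\end{equation}

\smallskip
\noindent{\sl The outer region.}
For $y>\frac54$ put $v=y-\frac54$ and $a=(v/y)^2\in(0,1)$. The map $y^{2/n}\theta\mapsto v^{2/n}\theta$ is a diffeomorphism of $\{y>\frac54\}$ onto $\rn\setminus\{0\}$. It stretches tangential directions by $a^{1/n}$ and the radial direction by $a^{1/n-1/2}$. So it multiplies the area element of $\partial E$ by
\[
J=\sqrt{a^2\nu_r^2+a(1-\nu_r^2)}\le1 .
\]
We claim that
\begin{equation}\label{collapse}
1-\nu_r\ge J-a\nu_r+(1-a)\nu_r^- .
\end{equation}
For $\nu_r<0$ this is the inequality $J\le1$. For $\nu_r\ge0$ it follows from the identity
\[
\big(1-(1-a)\nu_r\big)^2-J^2=(1-a)(1-\nu_r)^2 .
\]

Let $F$ be the image of $E\cap\{y>\frac54\}$, and let
\[
Q(\theta)=\int_{E_\theta\cap(5/4,\infty)}v^{p-1}dy .
\]
Then $|F|/\omega=p\bar Q\le\alpha\le e^{-L}$. The isoperimetric inequality for $F$ yields
\[
\frac1{P_1}\int_{\partial E\cap\{y>5/4\}}J\,d\Hm\ge\frac{P(F)}{P_1}\ge(p\bar Q)^{1-1/N}\ge\Big(1+\frac LN\Big)p\bar Q .
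\]
By \eqref{area}, the integral of $a\nu_r/P_1$ over the same part of $\partial E$ equals $\iint_{E_\theta\cap(5/4,\infty)}2v\,dy\,d\sigma$. Also $(1-a)y^2=y^2-v^2\ge1$. Since $np=2N$, integrating \eqref{collapse} gives
\begin{multline}\label{e2}
e_2\ge2\iint_{E_\theta\cap(5/4,\infty)}\big(k(v)+(L+1)v^{p-1}\big)\,dy\,d\sigma\\
+n\int\#\{\text{left endpoints of $E_\theta$ larger than }\tfrac54\}\,d\sigma .
\end{multline}

Set $h(v)=k(y)-k(v)-Lv^{p-1}$. The bounds on $k'$ give $h\le\frac52y^{p-1}-Lv^{p-1}$. Since $p-1\le1.003$, this shows that $h\le0$ for $v\ge\frac1{250}$, and that $h\le3.2$ for $v<\frac1{250}$. Thus
\begin{equation}\label{h}
2\int_0^\infty h_+\,dv\le\frac1{32}.
\end{equation}

\smallskip
\noindent{\sl Comparison on each ray.}
Inserting \eqref{e0}, \eqref{e1} and \eqref{e2} in \eqref{def}, we find
\begin{equation}\label{sum}
nD(E)\ge\int\Big(\frac72g^2+2n\cN_0+\frac n{16}\cN_1+2Q-\cL\Big)d\sigma-\frac72\bar g^2,
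\end{equation}
where
\[
\cL(\theta)=2\int_0^{5/4}|k|\,|\xi_\theta|\,dy+2\int_{E_\theta\cap(5/4,\infty)}h_+(v)\,dy .
\]
We show that $\cL\le3g^2+n\cN_0+2\cN_1$. There are three cases.
\begin{itemize}
\item[(a)] $\cN_1\ge1$. Then $\cL\le1+\frac5{32}+\frac1{32}\le2$, by \eqref{k} and \eqref{h}.
\item[(b)] $E_\theta\cap(\frac14,\infty)=\emptyset$. Then $g=-\frac34$ and $\cL\le1\le3g^2$.
\item[(c)] Otherwise, $E_\theta$ has a component $(y_0,y_1)$ with $0\le y_0<\frac14<y_1$, and no points beyond $y_1$. Then $g=\min\{y_1,\frac54\}-1$. The first term of $\cL$ is at most $ny_0^2+\frac52g^2\le n\cN_0+\frac52g^2$. The second term vanishes unless $g=\frac14$, in which case it is at most $\frac1{32}=\frac12g^2$.
\end{itemize}
With $\cR=g^2+\cN_0+\cN_1+Q$, inequality \eqref{sum} therefore gives
\begin{equation}\label{R}
nD(E)\ge\frac12\overline{\cR}-\frac72\bar g^2 .
\end{equation}

\smallskip
\noindent{\sl Conclusion.}
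On almost every ray,
\begin{equation}\label{rays}
\Big|\int_0^\infty py^{p-1}\xi_\theta\,dy-pg\Big|\le C\cR,\qquad
\int_0^\infty py^{p-1}|\xi_\theta|\,dy\le C(|g|+\cR).
\end{equation}
To see this, note that $y\le\frac94\max\{1,v\}$ for $y>\frac54$, so both left sides are always at most $C(1+Q)$. This suffices in cases (a) and (b), and in case (c) with $y_1>\frac54$, because then $\cR\ge\frac1{16}$. In the remaining case, the interval $(0,y_0)$ contributes at most $y_0^p\le\cN_0$ to each integral. The rest of the ray contributes $(1+g)^p-1=pg+O(g^2)$, or its absolute value.

Integrating \eqref{rays} in $\theta$ and using the volume constraint, we obtain
\[
|\bar g|\le C\overline{\cR},\qquad\alpha\le C\big(\overline{\cR}^{1/2}+\overline{\cR}\big).
\]
As $\alpha\le2$, the second estimate gives $\alpha^2\le C\overline\cR$. We also have $|\bar g|\le C\alpha$, since $py^{p-1}\ge\frac1{16}$ on $I$. Hence $\bar g^2\le C\alpha\overline\cR$. If $\eta$ is small enough, \eqref{R} gives $nD(E)\ge\frac14\overline\cR$, and so $\A^2(E)\le\alpha^2\le CnD(E)$.
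\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
Two equal balls far apart have asymmetry $1$ and deficit $2^{1/N}-1\le1/N$. Thus $K_N\ge N$.

For the upper bound, the dimensions $N<700$ are covered by \cite{FiMP}. Let $N\ge700$. By Proposition \ref{local} and approximation, it is enough to consider a bounded set $E$ with $\A(E)>\eta$.

Given a half-space $H$, let $\tau_H$ be the reflection in $\partial H$. The polarization of $E$ is
\[
E^H=(E\cap\tau_HE)\cup\big((E\cup\tau_HE)\cap H\big).
\]
It is bounded, and it satisfies $|E^H|=|E|$ and $P(E^H)\le P(E)$ \cite{BS}. Moreover, there is a sequence of half-spaces for which the iterated polarizations of $E$ converge in $L^1$ to a ball \cite{BS,VS}. Finitely many of them therefore produce a set of asymmetry less than $\eta$.

For $H_s=\{x\cdot e<s\}$, the set $E^{H_s}$ depends continuously on $s$ in $L^1$, and it equals $E$ for large $s$. So each polarization can be reached along a continuous path of sets which have the same volume and no larger perimeter. The asymmetry is continuous along these paths. Hence there is a set $E'$ with $\A(E')=\eta$ and $D(E')\le D(E)$. By Proposition \ref{local}, and since $\A(E)\le2$,
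\[
CN\,D(E)\ge\eta^2\ge\frac{\eta^2}4\A^2(E).\qedhere
\]
\end{proof}

\medskip
\noindent{\bf Step 2.} We return to the setting of Section 2. Let $u$ be admissible and fix $z\in\rn$. We write $r$ for $r(t)$ and $b$ for $b(r(t))$, and set
\[
m(t)=\frac{|U_t\cap B_{r}(z)|}{\mu(t)},\qquad W(t)=t^2b^2P_{r}.
\]

\begin{lemma}\label{prop}
If $0<t_1<t_0$, $r(t_0)>0$ and $r(t_1)<1$, then
\begin{equation}\label{mono}
m(t_0)-m(t_1)\le\int_{t_1}^{t_0}\frac Nr\bigg(3\sqrt{\frac{\dot r\,G}W}+\frac{G}{2t^2P_r\,b\,(\beta-b)}\bigg)dt .
\end{equation}
\end{lemma}

\begin{proof}
We may take $z=0$. Let $\chi\in C_c^\infty(B_1)$ be radial and nonincreasing, with $0\le\chi\le1$. Put $\chi_t(x)=\chi(x/r(t))$ and $M(t)=\int_{U_t}\chi_t\,dx$. It suffices to prove \eqref{mono} with $M/\mu$ in place of $m$, and then let $\chi\uparrow1_{B_1}$.

For fixed $x$, the function $t\mapsto1_{U_t}(x)\chi_t(x)$ is absolutely continuous on $[t_1,t_0]$, except for a possible jump at $t=u(x)$. Integrating in $x$ and using \eqref{coarea}, we see that $M$ is absolutely continuous and
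\[
M'=-\int_{\Sigma_t}\frac{\chi_t}{|\nabla u|}\,d\Hm+\frac{\dot r}r\int_{U_t}x\cdot\nabla\chi_t\,dx\le0 .
\]
Since $|x|\le r$ on the support of $\chi_t$, the divergence theorem gives
\[
\int_{U_t}x\cdot\nabla\chi_t\,dx\le r\int_{\partial^*U_t}\chi_t\,d\Hm-NM .
\]
Now $\mu'=-N\mu\dot r/r$, so we obtain the two bounds
\begin{equation}\label{two}
\Big(\frac M\mu\Big)'\le\frac{N\dot r}r,\qquad
\Big(\frac M\mu\Big)'\le\frac1\mu\Big(\dot r\int_{\partial^*U_t}\chi_t\,d\Hm-\int_{\Sigma_t}\frac{\chi_t}{|\nabla u|}\,d\Hm\Big).
\end{equation}

Where $\dot r=0$, the derivative is thus nonpositive. At a level where $\dot r>0$, write $\langle f\rangle=P_r^{-1}\int_{\Sigma_t}f\,d\Hm$ and
\[
V=\frac1{\dot r|\nabla u|},\qquad q=\frac1{t\,b\,\dot r},\qquad\gamma=\frac{\Hm(\Gamma_t)}{P_r},\qquad D=D(U_t).
\]
Then $\langle V\rangle=1$ by \eqref{speed}, and $\langle1\rangle=1+D-\gamma$. Since $\mu=rP_r/N$, \eqref{two} gives
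\[
\Big(\frac M\mu\Big)'\le\frac{N\dot r}r\min\{1,e\},\qquad e:=\langle(1-V)_+\rangle+\gamma=\langle(V-1)_+\rangle+D .
\]
In the same notation, the definition of $G$ reads
\[
Y:=\frac G{W\dot r}=X^2+2qD+2q\gamma\,\frac{\beta-b}b,\qquad X^2:=\Big\langle\frac{(q-V)^2}V\Big\rangle .
\]
By the Cauchy-Schwarz inequality, $\langle|q-V|\rangle\le X\le\sqrt Y$.

If $q\ge1$, the first expression for $e$ gives
\[
e\le X+q\gamma\le\sqrt Y+\frac{bY}{2(\beta-b)} .
\]
If $q<1$, the second one gives $e\le X+D$. In this case $1-q(1+D)\le\langle V-q\rangle\le X$, so
\[
\min\{1,D\}\le(1-q)+qD\le X+2qD\le X+Y .
\]
Therefore $\min\{1,e\}\le2X+\min\{1,Y\}\le3\sqrt Y$.

In both cases $\min\{1,e\}\le3\sqrt Y+bY/(2(\beta-b))$. Multiplying by $N\dot r/r$ and integrating proves the lemma.
\end{proof}

\medskip
\noindent{\bf Step 3.} The next proposition transfers isoperimetric stability to the eigenvalue, with explicit constants.

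\begin{proposition}\label{transfer}
Let $\beta\in(0,+\infty)$, and let $\Omega\subset\rn$ be open with $|\Omega|=\omega$. If $\delta>0$ and $\lambda_{1,\beta}(\Omega)<(1+\delta)\lambda$, then
\begin{equation}\label{tr}
\A(\Omega)\le\big(7\sqrt{K_N}+96\sqrt N\big)\sqrt\delta .
\end{equation}
\end{proposition}

\begin{proof}
Since $\A(\Omega)\le2$, we may assume $\sqrt{N\delta}<\frac1{48}$. Choose an admissible $u$ which vanishes a.e.\ outside $\Omega$ and has $\E(u)\le(1+\delta)\lambda$. By \eqref{G}, $\int_0^\infty G\,dt\le\delta\lambda$. Put
\[
r_1=1-8\sqrt{\delta/N},\qquad r_2=\min\{r_1,\ \ell/\sqrt2\}.
\]
By Lemma \ref{lower}, $\frac12\le r_2\le r_1<1-8\delta\le r(0)$. So there are levels $t_2,t_3>0$ with $r(t_2)=r_2$ and $\int_{U_{t_3}}u^2=\frac12$. Let $t_*=\min\{t_2,t_3\}$.

\smallskip
\noindent{\sl Choice of a level.}
We claim that
\begin{equation}\label{weight}
\int_0^{t_*}2t\,b\,P_r\,dt\ge\frac\lambda{48}.
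\end{equation}
Suppose first that $t_*=t_3$. By \eqref{ric}, $bP_r\ge\lambda\mu(t)$, so the integral is at least
\[
\lambda\int\min\{u,t_3\}^2dx\ge\lambda\int_{\{u\le t_3\}}u^2dx=\frac\lambda2 .
\]
Suppose now that $t_*=t_2<t_3$. Since $bP_r$ is nonincreasing in $t$, Lemmas \ref{ball}(i) and \ref{lower} show that the integral is at least
\[
t_2^2\,b(r_2)P_{r_2}\ge\frac{r_2}3\,t_2^2\,b'(r_2)P_{r_2}\ge\frac\lambda{48}.
\]
This proves \eqref{weight}.

Since $G\ge2t\,b\,P_r\,D(U_t)$, there is a level $t_0\in(0,t_*)$ with $D(U_{t_0})\le48\delta$. By \eqref{KN}, we can choose the center $z$ so that
\begin{equation}\label{start}
1-m(t_0)=\frac12\A(U_{t_0})\le\frac72\sqrt{K_N\delta}.
\end{equation}

\smallskip
\noindent{\sl Propagation.}
We look for a level $t_1$ such that
\begin{equation}\label{end}
r(t_1)\ge r_1,\qquad m(t_1)\ge m(t_0)-40\sqrt{N\delta}.
\end{equation}
If $r(t_0)\ge r_1$, take $t_1=t_0$. Otherwise take $t_1\in(0,t_0)$ with $r(t_1)=r_1$. In this case $r_2\le r(t_0)<r_1$, which forces $r_2=\ell/\sqrt2$. For $t\in[t_1,t_0]$ we then have $\ell/\sqrt2\le r\le r_1$ and $t<t_3$. Lemmas \ref{ball} and \ref{lower} give
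\[
r\ge\frac1{\sqrt2},\qquad b\ge\frac N8,\qquad t^2P_r\,b'(r)\ge\frac\lambda8,\qquad\beta-b\ge(1-r_1)\,b'(r).
\]
It follows that
\[
\int_{t_1}^{t_0}\frac{\dot r}W\,dt\le\frac8\lambda\int_{r_2}^{r_1}\frac{b'(s)}{b(s)^2}\,ds\le\frac{64}{N\lambda},
\qquad
t^2P_r\,b\,(\beta-b)\ge\frac\lambda8\sqrt{N\delta}.
\]
By Lemma \ref{prop} and the Cauchy-Schwarz inequality,
\[
m(t_0)-m(t_1)\le\sqrt2\,N\bigg(3\sqrt{\frac{64}{N\lambda}\,\delta\lambda}+\frac{4\delta}{\sqrt{N\delta}}\bigg)=28\sqrt2\,\sqrt{N\delta}.
\]
This proves \eqref{end}.

Finally, $U_{t_1}\subset\Omega$ up to a negligible set, and $r(t_1)^N\ge1-8\sqrt{N\delta}$. By \eqref{start} and \eqref{end},
\[
\frac12\A(\Omega)\le1-\frac{|\Omega\cap B_1(z)|}\omega\le1-m(t_1)\,r(t_1)^N\le\frac72\sqrt{K_N\delta}+48\sqrt{N\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{scale} we may assume $|\Omega|=\omega$. For finite $\beta$, we have $\lambda_{1,\beta}(\Omega)\ge\lambda$ by \eqref{G}. Let $\delta$ decrease to $\lambda_{1,\beta}(\Omega)/\lambda-1$ in \eqref{tr} and use Theorem \ref{iso}. This gives \eqref{new}. The Dirichlet case follows by letting $\beta\to+\infty$, because $\lambda_{1,\infty}(\Omega)\ge\lambda_{1,\beta}(\Omega)$ and $\lambda_{1,\beta}(B_1)\to\lambda_{1,\infty}(B_1)$ by \eqref{size}.

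For the last assertion, let $\Omega$ consist of two copies of $sB$ far apart, where $s=2^{-1/N}$. Then $\A(\Omega)=1$ and
\[
\lambda_{1,\beta}(\Omega)\le s^{-2}\lambda_{1,s\beta}(B)\le2^{2/N}\lambda_{1,\beta}(B)\le\Big(1+\frac2N\Big)\lambda_{1,\beta}(B).\qedhere
\]
\end{proof}

\section{Further remarks}

The order of the constant in \eqref{new} is optimal also among smooth convex sets arbitrarily close to the ball. Let $T=\operatorname{diag}(e^\varepsilon,e^{-\varepsilon},1,\dots,1)$, with $\varepsilon>0$. Composing the radial eigenfunction with $T^{-1}$ preserves its $L^2$ norm and multiplies its Dirichlet integral by $\frac1N\operatorname{tr}T^{-2}=1+\frac4N\sinh^2\varepsilon$. The boundary term is multiplied by $\int|T^{-1}\theta|\,d\sigma$, which is not larger. By the Brunn-Minkowski inequality, the asymmetry of $TB_1$ is attained at the origin, so
\[
\A(TB_1)=\int\big||T^{-1}\theta|^{-N}-1\big|\,d\sigma
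=N\varepsilon\int|\theta_1^2-\theta_2^2|\,d\sigma+O(\varepsilon^2)=\frac4\pi\,\varepsilon+O(\varepsilon^2).
\]
Thus, for every $N$ and every $\beta\in(0,+\infty]$,
\[
\frac{\lambda_{1,\beta}(TB_1)}{\lambda_{1,\beta}(B_1)}-1\le\Big(\frac{\pi^2}4+o(1)\Big)\frac{\A^2(TB_1)}N\qquad\text{as }\varepsilon\to0 .
\]

Theorem \ref{main} contains the upper bound in Theorem \ref{iso}. For a bounded Lipschitz set with $|\Omega|=\omega$, the constant test function gives $\lambda_{1,\beta}(\Omega)\le\beta P(\Omega)/\omega$. By \eqref{size}, $\lambda_{1,\beta}(B_1)/\beta\to N$ as $\beta\to0$. Hence \eqref{new} implies $D(\Omega)\ge c\,\A^2(\Omega)/N$. The family \eqref{new} therefore joins the quantitative isoperimetric inequality to the quantitative Dirichlet inequality, with a single constant.

The absolute constant $c$ can be computed from the proof. Its value is very small, because of the threshold $e^{-L}$ in Proposition \ref{local}, and we have not tried to optimize it. In a given dimension, any explicit bound for $K_N$ can be inserted in \eqref{tr} instead.

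It is asked in \cite{BFNT} whether the theory of special functions of bounded variation can be avoided when $\Omega$ is Lipschitz. In the argument above, that theory serves only to define the eigenvalue on rough sets and to state \eqref{coarea}. No free discontinuity problem is solved, and no regularity result for minimizers is used. For a bounded Lipschitz set, one can take $u\in H^1(\Omega)$ extended by zero. Then \eqref{coarea} reduces to the coarea formula in $\Omega$ and the layer cake formula on $\partial\Omega$.

\end{document}
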